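\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textsc{Remark}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\KH}{K\mathbb{H}}
\newcommand{\TC}{\mathit{TC}}
\newcommand{\THH}{\mathit{THH}}
\newcommand{\Wh}{\mathit{Wh}}
\newcommand{\KSp}{\mathit{KSp}}
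\newcommand{\trc}{\mathrm{trc}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\con}{\tau_{\ge 0}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Cobred}{\mathcal{C}_1^{\mathrm{red}}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\cc}{\mathsf{c}}

\title{The cyclotomic trace of the sphere and\\ the period map for Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

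\begin{abstract}
The spectrum $\CP^\infty_{-1}$ describes both the stable moduli space of Riemann surfaces and the topological cyclic homology of the sphere. The cyclotomic trace can therefore be read as a $p$-adic map from the stable $h$-cobordism space $\cH(*)$ to $\Z\times B\Gamma_\infty^+$. We prove that its composite with the period map to $\Z\times BSp_\infty(\Z)^+$ is null at every prime, and that the two maps form a fiber sequence exactly when $p$ is regular. This includes $p=2$.

The proof compares the connecting map of the trace with the index of the $\bar\partial$-operator, which turns out to play the role of the cyclotomic unit $\zeta-1$. At irregular primes the error term is computed by class groups and by units modulo cyclotomic units. We also describe $\cH(X)$, for simply connected $X$, in terms of reduced one-dimensional bordisms.
\end{abstract}

\section{Introduction}

The Thom spectrum $\CP^\infty_{-1}=MTSO_2$ is the answer to two different problems. Madsen and Weiss \cite{MW07} proved that $\Omega^\infty MTSO_2\simeq\Z\times B\Gamma_\infty^+$, where $\Gamma_\infty$ is the stable mapping class group. B\"okstedt, Hsiang, and Madsen \cite{BHM93} proved that $\TC(\Sph)\simeq\Sph\vee\Sigma MTSO_2$ after completion at a prime $p$. Now $K(\Sph)\simeq\Sph\vee\Wh(*)$, and $\Omega^{\infty+1}\Wh(*)$ is the stable space $\cH(*)$ of smooth $h$-cobordisms on a disc \cite{WJR13}. So the cyclotomic trace gives a map of $p$-complete infinite loop spaces
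\[
\trc\colon\cH(*)\longrightarrow\Z\times B\Gamma_\infty^+ .
\]

In his 2006 ICM address Madsen \cite{Mad07} asked why the same spectrum appears twice. Steinebrunner \cite{Ste20} took up this question, found a third model for $MTSO_2$ in the category of reduced one-dimensional bordisms, and proposed studying the trace by means of it. These results identify the target of $\trc$. They leave open whether the map itself has anything to do with surfaces.

Our main theorem shows that it does. The action of the mapping class group on first cohomology induces a map of infinite loop spaces $\per\colon\Z\times B\Gamma_\infty^+\to\Z\times BSp_\infty(\Z)^+$. We call it the \emph{period map}, since it comes from sending a Riemann surface to its Jacobian. We count $2$ as a regular prime.

\begin{theorem}\label{thm:A}
For every prime $p$ the composite of $p$-complete infinite loop spaces
\[
\cH(*)\xrightarrow{\ \trc\ }\Z\times B\Gamma_\infty^+\xrightarrow{\ \per\ }\Z\times BSp_\infty(\Z)^+
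\]
is null. It is a homotopy fiber sequence if and only if $p$ is regular. At regular primes there is hence an equivalence of $p$-complete spectra
\[
\Wh(*)\simeq\cofib\big(\con MTSO_2\xrightarrow{\ \per\ }\KSp(\Z)\big).
\]
\end{theorem}

In particular $\pi_n\Wh(*)\cong\pi_n(BSp_\infty(\Z)^+,B\Gamma_\infty^+)$ at regular primes, for all $n$. The theorem is $p$-adic and its proof is arithmetic. We do not construct a geometric map from $h$-cobordisms to surfaces.

\subsection*{The linearisation map and the index class}

At regular primes Rognes \cite{Rog02,Rog03} determined the fiber of the trace as an abstract spectrum, and used it to compute the cohomology and a range of homotopy groups of $\Wh(*)$. Blumberg and Mandell \cite{BM19,BM20} extended the study to all odd primes, and Cho \cite{Cho25} proved their duality theorem at $2$. Symplectic $K$-theory has been computed separately \cite{BK05,FGV22}, and at regular primes one finds the same connective spectrum. What Theorem \ref{thm:A} adds is that the two maps from $MTSO_2$ to this spectrum agree. To our knowledge the connecting map of the trace had not been identified before.

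The connecting map factors through the linearisation map
\[
\lin\colon MTSO_2\longrightarrow\Sigma^{-1}\TC(\Sph)\longrightarrow\Sigma^{-1}\TC(\Z),
\]
which has been studied in \cite{KR97,MS00,BM19,DR25}. We examine it in $p$-adic topological $K$-theory, where $KU^0(MTSO_2)=(q-1)^{-1}\Z_p[[q-1]]$. The index of $\bar\partial$ is the element $\ind=q/(q-1)$, which becomes the Todd series on setting $q=e^y$.

\begin{theorem}\label{thm:B}
Let $p$ be any prime. For every $\lambda\in KU^1(\TC(\Z))$ the series $h=\lin^*\lambda$ satisfies the distribution relation
\[
\sum_{\zeta^p=1}h(\zeta q)=p\,h(q^p).
\]
Moreover, $\ind=\lin^*\lambda$ for a class $\lambda$ that vanishes on $K(\Z)$.
\end{theorem}

The first assertion has a short proof using the trivial cyclotomic structure on $ku$. Devalapurkar and Raksit \cite{DR25} approach $\TC(\Z)$ in a related way, and for odd $p$ obtain much finer information about $\THH(\Z)$ than we need.

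\subsection*{Irregular primes and cyclotomic units}

For odd $p$, Coleman \cite{Col79} showed that the solutions of the distribution relation are the logarithmic derivatives of norm-compatible sequences in the fields $\Q_p(\zeta_{p^n})$. The Todd series is the logarithmic derivative of $q-1$, and so belongs to the sequence $\zeta_{p^n}-1$. This sequence is global. Hence class field theory, which Dwyer and Mitchell \cite{DM98} brought into $K(1)$-local homotopy theory, forces the corresponding class to vanish on $K(\Z)$. That is the reason for the null-homotopy in Theorem \ref{thm:A}.

The argument also measures what goes wrong at irregular primes. Let $\cE$, $\cZ$, and $\cA$ be the Iwasawa modules of $p$-units, cyclotomic $p$-units, and ideal classes of the fields $\Q(\zeta_{p^n})$. In section \ref{sec:index} we lift $\ind$ to a map $\gamma\colon MTSO_2\to G$, where $G$ is a topological model for $\KSp(\Z)$ that is accurate at regular primes.

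\begin{theorem}\label{thm:C}
Let $p$ be odd. The kernel of $\trc^*\colon KU^0(MTSO_2)\to KU^0(\Sigma^{-1}\Wh(*))$ is isomorphic to $\cE(-1)$, in such a way that the submodule generated by $\ind$ corresponds to $\cZ(-1)$. The trace lifts to a map $\Sigma^{-1}\Wh(*)\to\fib(\con\gamma)$ whose cofiber $D$ satisfies
\[
KU^0(D)\cong(\cE/\cZ)(-1)\qquad\text{and}\qquad KU^1(D)\cong\cA(-1).
\]
\end{theorem}

\subsection*{Application: $h$-cobordisms and one-dimensional bordisms}

Let $\Cobred(X)$ be the category from \cite{Ste20} of oriented one-dimensional bordisms with a map to $X$ and no closed components. For simply connected $X$ it models the non-trivial summand of $\TC(\Sph[\Omega X])$. Theorem \ref{thm:A} says how far this model is from the stable $h$-cobordism space $\cH(X)$.

\begin{corollary}\label{cor:D}
For $p$ regular and $X$ simply connected of finite type there is a homotopy fiber sequence of $p$-complete infinite loop spaces
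\[
\cH(X)\longrightarrow\Omega^2B\Cobred(X)\longrightarrow\Z\times BSp_\infty(\Z)^+,
\]
in which the first map is induced by the cyclotomic trace.
\end{corollary}

\subsection*{Outline}

The first part concerns the linearisation map. Section \ref{sec:recall} collects what we need about the trace and about power series, section \ref{sec:index} constructs $\gamma$, and section \ref{sec:distribution} proves the distribution relation. In the second part, section \ref{sec:connecting} compares $\gamma$ with the connecting map of the trace and completes Theorems \ref{thm:B} and \ref{thm:C}. Section \ref{sec:period} compares $\gamma$ with the period map and deduces Theorem \ref{thm:A} and Corollary \ref{cor:D}.

\setcounter{tocdepth}{1}
\tableofcontents

\part{The linearisation map}

\section{Recollections on $K$-theory and the cyclotomic trace}\label{sec:recall}

We fix a prime $p$. All spectra and tensor products are $p$-completed unless stated otherwise. We abbreviate $M:=MTSO_2$ and $\Wh:=\Wh(*)$.

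\subsection{Adams operations}

Let $L$ denote $K(1)$-localisation, and put $J:=L\Sph$ and $j:=\con J$. Bounded above spectra and $H\Z$-modules are $L$-acyclic. In particular $LX\simeq L\con X$.

The groups $KU^n(X)$ depend only on $LX$, and they all vanish only if $LX=0$. They are modules over $\Lambda:=KU^0(KU)=\Z_p[[\Z_p^\times]]$, where $b\in\Z_p^\times$ acts as the Adams operation $\psi^b$. For a $\Lambda$-module $N$ we write $N(n)$ for the module on which $b$ acts as $b^n\psi^b$. Then $KU^{n+2}(X)\cong KU^n(X)(-1)$, and evaluation on an element of $\pi_{2n}X$ is a $\Lambda$-linear map $KU^0(X)\to\pi_{2n}KU=\Z_p(n)$. Let $\chi^n\colon\Lambda\to\Z_p$ be the ring map with $\chi^n(\psi^b)=b^n$.

If $p$ is odd, then $\psi^{-1}$ splits modules as $N=N^+\oplus N^-$, and likewise $KU=KU^+\vee KU^-$. The ring $\Lambda$ is a product of $p-1$ copies of $\Z_p[[T]]$, and $u\in\Lambda^-$ is a unit if and only if $\chi^i(u)$ is a unit for all odd $i$ with $1\le i\le p-2$. If $p=2$, then $\Lambda$ is local. We fix a topological generator $a$ of $\Z_p^\times$ for $p$ odd, and set $a=3$ for $p=2$.

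\subsection{Topological cyclic homology of the sphere}

Let $\T$ be the circle group. By \cite{NS18} every connective cyclotomic spectrum $Y$ has a fiber sequence
\begin{equation}\label{eq:NS}
\TC(Y)\longrightarrow Y^{h\T}\xrightarrow{\ \varphi-\can\ }Y^{t\T}.
\end{equation}
If $Y$ is a commutative algebra, then $\varphi$ and $\can$ are ring maps. A connective spectrum $E$ has a trivial cyclotomic structure $E^\triv$, and $\THH(\Sph)=\Sph^\triv$. For this structure $\varphi=\can\circ[p]^*$, where $[p]$ is the self-map of $B\T$ induced by the $p$th power. The assembly map $E\otimes\TC(Y)\to\TC(E^\triv\otimes Y)$ is an equivalence by \cite[Theorem 2.7]{CMM21}.

We have $M=(S^{-\C})_{h\T}$ for the standard representation $\C$. The cofiber of $S^{-\C}\to S^0$ is coinduced. So $(E\otimes S^{-\C})^{h\T}$ is the fiber $\bar E^{h\T}$ of $E^{h\T}\to E$, and the norm sequence of $E\otimes S^{-\C}$ reads
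\begin{equation}\label{eq:norm}
\bar E^{h\T}\xrightarrow{\ \can\ }E^{t\T}\xrightarrow{\ \delta\ }\Sigma^2E\otimes M .
\end{equation}

\begin{lem}\label{lem:TCS}
The fiber of $\TC(E^\triv)\to E$ is $\Sigma E\otimes M$. The connecting map $E^{t\T}\to\Sigma\TC(E^\triv)$ of \eqref{eq:NS} is $\delta$ followed by the inclusion of this fiber.
\end{lem}
\begin{proof}
The fiber in question is that of $\can\circ([p]^*-1)\colon\bar E^{h\T}\to E^{t\T}$. The self-map $[p]-1$ of $\Sigma^\infty B\T$ multiplies $H_{2n}$ by $p^n-1$ for $n\ge1$, so it is a $p$-adic equivalence. Thus $[p]^*-1$ is an equivalence of $\bar E^{h\T}$, and precomposing with it does not change the cofiber of $\can$.
\end{proof}

This identification is natural in $E$ and compatible with assembly. For $E=\Sph$ it is, up to sign, the equivalence of \cite{BHM93} in the form given in \cite[Proposition IV.3.4]{NS18}.

\begin{defn}
We regard $\Wh$ as the fiber of $K(\Sph)\to\THH(\Sph)=\Sph$, so that the cyclotomic trace restricts to $\trc\colon\Wh\to\Sigma M$. We put
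\[
\Phi:=L\fib\big(K(\Z)\to\TC(\Z)\big)\qquad\text{and}\qquad
\partial\colon M\xrightarrow{\ \lin\ }\Sigma^{-1}\TC(\Z)\longrightarrow\Phi .
\]
\end{defn}

\begin{fact}\label{fact:trace}
\begin{enumerate}
\item[(i)] There is a cofiber sequence $\Sigma^{-1}\Wh\xrightarrow{\trc}\con M\xrightarrow{\partial}\con\Phi$, and $\partial$ is an isomorphism on $\pi_0$.
\item[(ii)] The map $LK(\Z)\to L\TC(\Z)$ is equivalent to $LK(\Z[1/p])\to LK(\Q_p)$.
\item[(iii)] The map $\TC(\Sph)\to\TC(\Z)$ is $(2p-2)$-connected.
\end{enumerate}
\end{fact}
\begin{proof}[References]
By \cite{DGM13} the traces of $\Sph$ and $\Z$ have the same fiber. It agrees with $\Phi$ on connective covers, by \cite{BM20} for $p$ odd and by \cite{Rog02} or \cite{Cho25} for $p=2$. Since $\pi_n\Wh=0$ for $n\le1$, this gives (i). Part (ii) combines \cite{HM97} with the localisation sequences, see \cite{BM20}. Part (iii) holds because $\Sph\to\Z$ is $p$-adically $(2p-3)$-connected.
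\end{proof}

\subsection{Power series}

\begin{defn}
Put $x=q-1$, and define
\[
R_0:=\Z_p[[x]],\qquad P:=x^{-1}R_0,\qquad R:=R_0[1/x]^\wedge_p .
\]
These are $\Lambda$-modules via $(\psi^bf)(q)=f(q^b)$. The ring $R$ has the endomorphism $(\varphi f)(q)=f(q^p)$, and is free over $\varphi(R)$ on $1,q,\dots,q^{p-1}$. Define
\[
\sigma\Big(\sum_{i=0}^{p-1}q^i\varphi(f_i)\Big):=f_0,\qquad
\res(f):=\text{the coefficient of $x^{-1}$ in $f/q$},
\]
and let $W:=\{h\in P\mid\sigma h=h\}$.
\end{defn}

Thus $\res(f)$ is the residue of $f\,d\log q$. The operator $\sigma$ is usually called $\psi$, a letter we need for Adams operations. It satisfies $p\,(\sigma h)(q^p)=\sum_{\zeta^p=1}h(\zeta q)$, so $W$ is the module of solutions of the distribution relation. The following is standard, see \cite{CS06} and \cite{Col10}.

\begin{fact}\label{fact:sigma}
The operator $\sigma$ is $\Lambda$-linear and preserves $R_0$. It satisfies $\sigma(\varphi(f)h)=f\sigma(h)$ and $\res\circ\,\sigma=\res$. Its kernel on $R_0$ is the free $\Lambda$-module on $q$.
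\end{fact}

\section{The index class}\label{sec:index}

Let $y\in H^2(B\T)$ be the Euler class, and write $y^{-1}$ for the Thom class of $M$. Then $H^{2n}(M;\Q)$ is spanned by $y^n$ for $n\ge-1$, and $y^n$ gives rise to the class $\kappa_n$ of surface bundles. Let $\ind\in KU^0(M)$ be the $K$-theoretic Thom class with Chern character
\[
\frac1{1-e^{-y}}=\frac1y+\frac12+\frac y{12}+\cdots .
\]
By the Thom isomorphism $KU^0(M)=R_0\cdot\ind$. We obtain an isomorphism of $\Lambda$-modules
\[
KU^0(M)\cong P,\qquad\ind=\frac q{q-1},
\]
under which the Chern character of $h$ is $h(e^y)$. The constant $1\in P$ comes from the Becker--Gottlieb map $t\colon M\to\Sigma^\infty B\T_+\to\Sph$.

\begin{lem}\label{lem:P}
\begin{enumerate}
\item[(i)] We have $\ind\in W$ and $\ind+\psi^{-1}\ind=1$.
\item[(ii)] The elements of $P$ fixed by $\psi^a$ are the constants.
\item[(iii)] If $h\in P$ vanishes on $\pi_{2n}M$ for all $n\ge0$, then $h=0$.
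\end{enumerate}
\end{lem}
\begin{proof}
Writing $\ind=(q+q^2+\dots+q^p)/(q^p-1)$ shows that $\sigma(\ind)=\ind$. The second formula in (i) is immediate. Part (ii) holds because $\psi^a$ multiplies the coefficient of $y^n$ by $a^n$. In (iii) we have $h(e^y)=r/y$ for some $r$. So $xh\cdot\log q=rx$ as power series that converge on the open unit disc. Evaluating at a primitive $p$th root of unity gives $r=0$.
\end{proof}

Let $\KH\simeq\Sigma^4KO$ be quaternionic $K$-theory, with its usual maps $\hh\colon KU\to\KH$ and $\cc\colon\KH\to KU$. They commute with the action of $\Lambda$ and satisfy $\cc\hh=1+\psi^{-1}$. The fiber of $\cc$ is given by $\eta\colon\Sigma\KH\to\KH$.

\begin{defn}
Define $G$ by the fiber sequence
\[
G\xrightarrow{\ \iota\ }KU\xrightarrow{\ \hh(\psi^a-1)\ }\KH .
\]
\end{defn}

\begin{lem}\label{lem:MG}
Composition with $\iota$ is a bijection
\[
[M,G]\cong\{h\in P\mid(\psi^a-1)(1+\psi^{-1})h=0\}.
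\]
\end{lem}
\begin{proof}
The spectrum $M$ is filtered by the $\CP^{2k}_{-1}$ for $k\ge0$. The quotients are $\Sigma^{4k-2}C\eta$, because $Sq^2y^{2k-1}=y^{2k}$. Since $KO\otimes C\eta\simeq KU$, the $\KH$-cohomology of each quotient is concentrated in even degrees. The restriction maps are therefore surjective, and $\KH^{\mathrm{odd}}(M)=0$. It follows that $[M,G]$ is the kernel of $\hh(\psi^a-1)$ on $P$, and that $\cc$ is injective on $\KH^0(M)$.
\end{proof}

\begin{defn}
Let $\gamma\colon M\to G$ be the unique map with $\iota\gamma=\ind$. It exists by lemmas \ref{lem:P}(i) and \ref{lem:MG}.
\end{defn}

\begin{lem}\label{lem:Godd}
For $p$ odd $G\simeq J\vee KU^-$ and $\gamma=(\tfrac12t,\ind^-)$. Moreover $KU^1(G)=0$, and $\gamma^*$ maps $KU^0(G)=\Lambda\cdot\iota$ isomorphically onto $\Lambda\cdot\ind=\Z_p\oplus\Lambda^-\ind^-$.
\end{lem}
\begin{proof}
The map $\cc$ identifies $\KH$ with $KU^+$, and the fiber of $\psi^a-1$ on $KU^+$ is $J$. This gives the splitting, and the formula for $\gamma$ follows from $\ind^+=\frac12$ and lemma \ref{lem:MG}. Hence $KU^0(G)=\Z_p\oplus\Lambda^-$ and $KU^1(G)=0$. For odd $n\ge1$ the coefficient of $y^n$ in $\ind$ is $B_{n+1}/(n+1)!\neq0$. So if $u\in\Lambda^-$ annihilates $\ind$, then $\chi^n(u)=0$ for all these $n$, and $u=0$ by Weierstrass preparation.
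\end{proof}

\section{The distribution relation}\label{sec:distribution}

The idea is that $q-1$ becomes invertible in the $K(1)$-local homotopy fixed points of $ku\otimes\THH(\Z)$. This creates relations which are not present for the sphere. We first express the pairing between the $K$-homology and the $K$-cohomology of $M$ as a residue.

Let $\beta$ be the Bott class, and $q\in\pi_0ku^{h\T}$ the class of the standard representation. We have $x=\beta z$ for a complex orientation $z\in\pi_{-2}ku^{h\T}$. Then $\pi_{2n}ku^{h\T}=\beta^nR_0$ for $n\ge0$, and $\pi_{2n}ku^{t\T}=z^{-n}R_0$. On $ku$-modules $L$ inverts $\beta$ and then $p$-completes. Therefore
\[
\pi_0L(ku^{h\T})=R_0\qquad\text{and}\qquad\pi_0L(ku^{t\T})=R .
\]
Under these identifications $\can$ is the inclusion, and the Frobenius of $ku^\triv$ is $f(q)\mapsto f(q^p)$. The map $\delta$ of \eqref{eq:norm} induces $\delta\colon R\to\pi_{-2}L(ku\otimes M)$, and a class $h\in KU^0(M)$ induces $\langle h,-\rangle\colon\pi_{-2}L(ku\otimes M)\to\pi_{-2}KU$.

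\begin{lem}\label{lem:residue}
There is a constant $c\ne0$ such that $\langle h,\delta f\rangle=c\beta^{-1}\res(fh)$ for all $h\in P$ and $f\in R$.
\end{lem}
\begin{proof}
The sequence \eqref{eq:norm} exists without completion for every spectrum $E$. It is natural in $E$, and $E^{h\T}$-linear if $E$ is a commutative ring spectrum. For $E=H\Q$ we have $\pi_*E^{t\T}=\Q[y^{\pm1}]$, the map $\delta$ is the quotient by $y\Q[y]$, and $y$ acts on the target by the cap product.\footnote{With the opposite sign convention for this action, $h$ is replaced by $\psi^{-1}h$ in the lemma. This does not affect proposition \ref{prop:distribution}, as $W$ is stable under $\psi^{-1}$.} Hence
\[
\langle y^n,\delta y^m\rangle=\langle y^{-1},\delta y^{m+n+1}\rangle
\]
equals $c:=\langle y^{-1},\delta1\rangle\ne0$ if $m+n=-1$, and vanishes otherwise. So the pairing is $c$ times the residue at $y=0$.

By linearity the same holds for $E=ku\otimes\Q=H\Q_p[\beta]$. The map $ku\to E$ sends $q$ to $e^{\beta y}$. For $f\in R_0[1/x]$ some $\beta^kf$ lies in $\pi_{2k}ku^{t\T}$, and we get
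\[
\langle h,\delta f\rangle=c\operatorname{Res}_{y=0}f(e^{\beta y})h(e^{\beta y})\,dy=c\beta^{-1}\res(fh).
\]
Both sides are $p$-adically continuous in $f$, so the formula holds on $R$.
\end{proof}

\begin{prop}\label{prop:distribution}
For every prime $p$ the image of $\lin^*\colon KU^1(\TC(\Z))\to P$ lies in $W$.
\end{prop}
\begin{proof}
Consider the cyclotomic commutative ring spectrum $Y:=ku^\triv\otimes\THH(\Z)$. Its underlying spectrum is an $H\Z$-module, so $\Sigma Y_{h\T}$ is $L$-acyclic. Therefore $\can\colon L(Y^{h\T})\to L(Y^{t\T})$ is an equivalence, an observation which is also central to \cite{BCM20}. So the ring $B:=\pi_0L(Y^{t\T})$ has the ring endomorphism $\varphi_B:=\varphi\circ\can^{-1}$.

The unit $ku^\triv\to Y$ induces a ring map $i\colon R\to B$. By naturality of $\varphi$ and $\can$, the ring maps $\varphi_B\circ i$ and $i\circ\varphi$ agree on $R_0$. They therefore agree on $R_0[1/x]$. For $f\in R_0[1/x]$ we obtain
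\[
i(\varphi f-f)=(\varphi-\can)\big(\can^{-1}i(f)\big).
\]
This element is killed by the connecting map $B\to\pi_{-1}L\TC(Y)=\pi_{-1}L(ku\otimes\TC(\Z))$. By lemma \ref{lem:TCS} and naturality of the connecting map, $\delta(\varphi f-f)$ lies in the kernel of
\[
\lin_*\colon\pi_{-2}L(ku\otimes M)\longrightarrow\pi_{-1}L(ku\otimes\TC(\Z)).
\]
Now let $h=\lin^*\lambda$. Then $\langle h,\delta(\varphi f-f)\rangle=0$, and lemma \ref{lem:residue} and fact \ref{fact:sigma} give
\[
0=\res\big((\varphi f-f)h\big)=\res\big(f\cdot(\sigma h-h)\big).
\]
Taking $f=qx^k$ for all $k\in\Z$ shows that every coefficient of $\sigma h-h$ vanishes.
\end{proof}

\part{The period fiber sequence}

We now compare $\gamma$ with two other maps out of $M$: the connecting map $\partial$ of the trace, and the period map.

\section{The connecting map of the trace}\label{sec:connecting}

The goal of this section is the following theorem. We prove it separately for odd primes and for $p=2$.

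\begin{thm}\label{thm:rho}
For every prime $p$ there is a map $\rho\colon\Phi\to G$ with $\rho\circ\partial\simeq\gamma$. If $p$ is regular, then $\rho$ is an equivalence.
\end{thm}

\subsection{Odd primes}

Let $p$ be odd, and choose compatible roots of unity $\zeta_{p^n}$.

\begin{defn}
Taking limits along norm maps, define the $\Lambda$-modules
\[
\cU:=\lim\big(\Q_p(\zeta_{p^n})^\times\big)^\wedge_p,\qquad
\cE:=\lim\Z[\zeta_{p^n},1/p]^\times\otimes\Z_p,\qquad
\cA:=\lim\mathrm{Cl}(\Q(\zeta_{p^n}))\otimes\Z_p .
\]
Let $\cZ\subset\cE$ be the submodule generated by the sequence $(\zeta_{p^n}-1)_n$. Let $\cX$ be the Galois group of the maximal abelian pro-$p$ extension of $\Q(\zeta_{p^\infty})$ that is unramified outside $p$.
\end{defn}

\begin{fact}\label{fact:Iwasawa}
\begin{enumerate}
\item[(i)] The reciprocity map fits into an exact sequence $0\to\cE\to\cU\to\cX\to\cA\to0$.
\item[(ii)] There is a $\Lambda$-linear isomorphism $\Col\colon\cU(-1)\to W$ that sends $(\zeta_{p^n}-1)_n$ to $q/(q-1)$.
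\item[(iii)] We have $\cE^-=\Z_p(1)$. If $p$ is regular, then $\cA=0$ and $\cE=\cZ$. If $p$ is irregular, then $\cA^-\ne0$.
\end{enumerate}
\end{fact}
\begin{proof}[References]
For (i) see \cite[Chapter XI]{NSW08}, noting that the prime above $p$ is principal. The map in (ii) sends a sequence with Coleman power series $f$ to $qf'/f$. It identifies the principal units with $W\cap R_0$ by \cite{Col79}, see \cite[Chapter 2]{CS06}. These submodules have complements generated over $\Z_p$ by $(\zeta_{p^n}-1)_n$ and by $q/(q-1)$, respectively. In (iii), $\varepsilon/\bar\varepsilon$ is a root of unity for every $p$-unit $\varepsilon$. The remaining claims follow from \cite[Theorems 5.34 and 8.2, Corollary 10.5]{Was97}.
\end{proof}

\begin{fact}[\cite{DM98}]\label{fact:DM}
The unit identifies both $KU^0(K(\Z[1/p]))$ and $KU^0(K(\Q_p))$ with $\Z_p$. There are $\Lambda$-linear isomorphisms
\[
KU^{-1}(K(\Q_p))\cong\cU\qquad\text{and}\qquad KU^{-1}(K(\Z[1/p]))\cong\cX,
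\]
under which $\Z[1/p]\to\Q_p$ induces the reciprocity map.
\end{fact}

Here both groups are Pontryagin dual to the \'etale cohomology group $H^1(-;\Q_p/\Z_p)$ of the $p$-cyclotomic tower, by Thomason's descent spectral sequence. This accounts for the last clause. Put
\[
V:=KU^1(\TC(\Z))=KU^0(\Sigma^{-1}\TC(\Z)).
\]
Facts \ref{fact:trace}(ii), \ref{fact:Iwasawa}(i), and \ref{fact:DM} and the long exact sequence of $\Phi$ give
\begin{equation}\label{eq:KPhi}
V=\cU(-1),\qquad KU^0(\Phi)=\cE(-1),\qquad KU^1(\Phi)=\cA(-1).
\end{equation}
The map $KU^0(\Phi)\to V$ is the inclusion, and $\partial^*$ is the restriction of $\lin^*$.

\begin{fact}[\cite{BoM94}, see also \cite{Rog03,DR25}]\label{fact:TCZ}
With $\ell$ the connective Adams summand,
\[
\TC(\Z)\simeq j\vee\Sigma j\vee\bigvee_{0\le k\le p,\ k\ne1,\,p-1}\Sigma^{2k-1}\ell .
\]
\end{fact}

We now have two $\Lambda$-linear maps $V\to W$, namely $\Col$ and, by proposition \ref{prop:distribution}, $\lin^*$. We do not need to know that they are equal. The following comparison is enough.

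\begin{lem}\label{lem:compare}
On $V^-$ we have $\lin^*=u\cdot\Col$ for a unit $u\in\Lambda^-$. Both maps send the $\psi^a$-invariants of $V$ isomorphically onto the constants $\Z_p\subset W$.
\end{lem}
\begin{proof}
The indices $k$ in fact \ref{fact:TCZ} represent each residue class modulo $p-1$ once, so the last wedge localises to $\Sigma KU$. Let $v\colon\Sigma^{-1}\TC(\Z)\to KU$ be the resulting projection. Let $e\colon\Sigma^{-1}\TC(\Z)\to j\to KU$ be the class coming from the second summand. Then $V=\Lambda v\oplus\Z_pe$, where $\Lambda v$ is free and $\Z_pe$ is the module of invariants.

By fact \ref{fact:TCZ} the class $e$ is surjective on $\pi_0$, and $v$ is surjective on $\pi_{2i}$ for odd $i$ with $1\le i\le p-2$. In these degrees $\pi_{2i+1}\TC(\Sph)\to\pi_{2i+1}\TC(\Z)$ is onto by fact \ref{fact:trace}(iii), and the summand $\Sph$ of $\TC(\Sph)$ contributes only a finite group. As $\pi_{2i}KU$ is torsion-free, we conclude that $\lin^*e$ is surjective on $\pi_0$, and that $\lin^*v$ is surjective on $\pi_{2i}$ for the above $i$.

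The class $\lin^*e$ is invariant, hence a constant by lemma \ref{lem:P}(ii), and by surjectivity on $\pi_0$ it is a unit. This proves the second claim for $\lin^*$. For $\Col$ it holds because $\Col$ is an isomorphism.

The module $W^-$ is free over $\Lambda^-$ on $w:=\Col(v^-)$, so $\lin^*v^-=uw$ for some $u\in\Lambda^-$. For $i$ as above choose $m\in\pi_{2i}M$ on which $\lin^*v$ evaluates to a generator of $\Z_p(i)$. Since $i$ is odd, this value is $\langle uw,m\rangle=\chi^i(u)\langle w,m\rangle$. So $\chi^i(u)$ is a unit for all these $i$, and $u$ is a unit.
\end{proof}

\begin{cor}\label{cor:units}
\end{cor}
\vspace{-2\baselineskip}
\begin{prop}\label{prop:units}
The map $\partial^*\colon\cE(-1)\to P$ is injective and sends $\cZ(-1)$ onto $\Lambda\cdot\ind$.
\end{prop}
\begin{proof}
By fact \ref{fact:Iwasawa}(iii) the module $\cE(-1)^+=\Z_p$ consists of invariants, so lemma \ref{lem:compare} gives injectivity. The isomorphism $\Col$ sends $\cZ(-1)$ onto $\Lambda\cdot\ind=\Z_p\oplus\Lambda^-\ind^-$. By lemma \ref{lem:compare} the maps $\Col$ and $\lin^*$ differ by a unit on each of these two summands, so they have the same image.
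\end{proof}

\begin{proof}[Proof of theorem \ref{thm:rho} for odd $p$]
By proposition \ref{prop:units} there is a unique class $\xi\in KU^0(\Phi)$ with $\partial^*\xi=\ind$, and it generates $\cZ(-1)$. As $\partial^*$ is injective, $(\psi^a-1)(1+\psi^{-1})\xi=0$. Since $\cc$ is split injective, $\hh(\psi^a-1)\xi=0$. So $\xi$ lifts to a map $\rho\colon\Phi\to G$, and $\rho\partial\simeq\gamma$ by lemma \ref{lem:MG}.

By lemma \ref{lem:Godd} the map $\rho^*\colon KU^0(G)\to KU^0(\Phi)$ is injective with image $\cZ(-1)$, and $KU^1(G)=0$. With \eqref{eq:KPhi} this gives
\begin{equation}\label{eq:defect}
KU^0(\fib\rho)\cong(\cE/\cZ)(-1)\qquad\text{and}\qquad KU^1(\fib\rho)\cong\cA(-1).
\end{equation}
For regular $p$ both groups vanish by fact \ref{fact:Iwasawa}(iii). As $\fib\rho$ is $K(1)$-local, it is then trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By fact \ref{fact:trace}(i) the kernel of $\trc^*$ is the image of $\partial^*$, so the first claim is proposition \ref{prop:units}. The factorisation $\gamma\simeq\rho\partial$ gives a cofiber sequence
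\[
\Sigma^{-1}\Wh\longrightarrow\fib(\con\gamma)\longrightarrow\fib(\con\rho).
\]
Hence $LD\simeq\fib\rho$, and the second claim is \eqref{eq:defect}.
\end{proof}

\subsection{The prime $2$}

Let $p=2$. Here we start from the known homotopy type of $\Phi$.

\begin{fact}[\cite{Rog02}]\label{fact:Rognes}
There is an equivalence $\Phi\simeq G$.
\end{fact}
\begin{proof}[References]
In \cite[\S3]{Rog02} the fiber of the trace is identified with the fiber of a map $\Sigma^{-2}ku\to\Sigma^4ko$ that localises to $\hh(\psi^3-1)$. One can also argue from \cite{Cho25}, where $\Sigma\Phi$ is identified with the Anderson dual of $LK(\Z)$. The spectrum $LK(\Z)$ is the fiber of $KO\to KU\xrightarrow{\psi^3-1}KU$. Anderson duality turns complexification into $\hh$ and $\psi^3$ into $\psi^{1/3}$, and $\psi^{1/3}-1$ is a unit multiple of $\psi^3-1$.
\end{proof}

Such an equivalence carries no information about $\partial$. This is supplied by the distribution relation, through the following lemma.

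\begin{lem}\label{lem:two}
If $h\in W$ satisfies $(\psi^3-1)(1+\psi^{-1})h=0$, then $h\in\Lambda\cdot\ind$.
\end{lem}
\begin{proof}
Call $h$ \emph{odd} if $\psi^{-1}h=-h$, that is, if $h(e^y)$ is an odd series in $y$. By lemma \ref{lem:P}(ii) the element $h+\psi^{-1}h$ is a constant. After subtracting this multiple of $\ind$ we may assume that $h$ is odd.

Write $h=rx^{-1}+r'+\cdots$ with $r,r'\in\Z_2$. The constant term of $h(e^y)$ is $r'-r/2$, so $r=2r'$. The element $(1-\psi^{-1})\ind=2\,\ind-1$ is odd and has polar part $2x^{-1}$. Subtracting $r'$ times this element, we may assume that $h$ is an odd element of $W\cap R_0$.

The $\Lambda$-linear map $1-\varphi$ is injective on odd elements. Since $\sigma\varphi=1$, it sends $W\cap R_0$ into the kernel of $\sigma$ on $R_0$, which is free on $q$ by fact \ref{fact:sigma}. The odd elements of this free module are the multiples of $q-q^{-1}$. So it suffices to find an odd $k\in\Lambda\cdot\ind\cap R_0$ for which $(1-\varphi)k$ generates $\Lambda\cdot(q-q^{-1})$.

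Take $k:=(3\psi^3-2-\psi^{-1})\,\ind$. The series $\ind-\frac12$ is odd, and expanding gives
\[
k(e^y)=\frac{1-2+1}{y}+\frac{3-2-1}{2}+\frac{9-2+1}{12}\,y+\dots=\frac23\,y+\cdots .
\]
So $k$ is odd and lies in $R_0$. Write $(1-\varphi)k=\mu\cdot(q-q^{-1})$ with $\mu\in\Lambda$. Comparing coefficients of $y$ gives $-\frac23=2\chi^1(\mu)$. Thus $\chi^1(\mu)$ is a unit, and so is $\mu$, because $\Lambda$ is local.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:rho} for $p=2$]
Choose an equivalence $\rho_0\colon\Phi\to G$ and put $h:=\iota\rho_0\partial\in P$. As $\partial$ factors through $\lin$, proposition \ref{prop:distribution} gives $h\in W$. By lemmas \ref{lem:MG} and \ref{lem:two} we have $h=u\cdot\ind$ for some $u\in\Lambda$.

The map $\partial$ is an isomorphism on $\pi_0$. So is $\iota$, because $\pi_1\KH=0$ and $\psi^3-1$ vanishes on $\pi_0KU$. Hence $\chi^0(u)$ is a unit, and $u$ is a unit. The actions of $u^{-1}$ on $KU$ and on $\KH$ induce a self-equivalence $\tilde u$ of $G$ with $\iota\tilde u\simeq u^{-1}\iota$. The equivalence $\rho:=\tilde u\rho_0$ satisfies $\iota\rho\partial=\ind$, and so $\rho\partial\simeq\gamma$ by lemma \ref{lem:MG}.
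\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The first claim is proposition \ref{prop:distribution}. For the second, let $\lambda$ be the composite of $\Sigma^{-1}\TC(\Z)\to\Phi$ with $\iota\rho$. It vanishes on $K(\Z)$ because it factors through $\Phi$, and $\lin^*\lambda=\iota\rho\partial=\ind$.
\end{proof}

\section{The period map}\label{sec:period}

\subsection{Symplectic $K$-theory of the integers}

Let $\KSp(\Z)$ be the connective $K$-theory spectrum of unimodular symplectic forms over $\Z$. It has a forgetful map $F\colon\KSp(\Z)\to K(\Z)$. It also has a map $\Hdg\colon\KSp(\Z)\to ku$, coming from $Sp_{2g}(\R)\simeq U(g)$. We normalise $\Hdg$ so that the first cohomology of a family of Riemann surfaces is sent to the vector bundle $H^1(\cO)$.

\begin{fact}\label{fact:per}
The symplectic representations of the mapping class groups are induced by a map of spectra $\per\colon\con M\to\KSp(\Z)$. On $\pi_0$ it sends the closed surface of genus $g$ to $g-1$ hyperbolic planes.
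\end{fact}
\begin{proof}[References]
That $\Z\times B\Gamma_\infty^+\to\Z\times BSp_\infty(\Z)^+$ is an infinite loop map is due to Tillmann \cite{Til00}, see also \cite{Zem17}. Her infinite loop structure on the source is that of $\Omega^\infty M$, by \cite{Wah04,MT01,MW07}. Adding a handle adds a hyperbolic plane, and the torus is zero in $\pi_0M$.
\end{proof}

\begin{fact}\label{fact:KSp}
\begin{enumerate}
\item[(i)] Let $p$ be odd, and let $K(\Z)^+$ be the summand of $K(\Z)$ fixed by duality. Then
\[
(F,\Hdg)\colon\KSp(\Z)\longrightarrow K(\Z)^+\vee\con KU^-
\]
is an equivalence. The spectrum $K(\Z)^+$ is the connective cover of its $K(1)$-localisation, and $\pi_nK(\Z)^+=0$ for $n>0$ with $n\equiv0,1\bmod4$. If $p$ is regular, then the unit induces an equivalence $j\to K(\Z)^+$.
\item[(ii)] For $p=2$ there is an equivalence $\KSp(\Z)\simeq\con G$ under which $\Hdg$ corresponds to $\iota$.
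\end{enumerate}
\end{fact}
\begin{proof}[References]
The splitting in (i) is in \cite[\S3]{FGV22}. Duality acts as $(-1)^i$ on $K_{2i-1}(\Z)$ and $K_{2i-2}(\Z)$ in positive degrees, and the other claims are the standard computation of these groups \cite[Chapter VI]{Wei13}.

For (ii), the map $\KSp(\Z)\to\KSp(\Z[1/2])$ is a $2$-adic equivalence by \cite{CDH20}. By \cite{BK05,BKO11} the target is the pullback of $\hh\colon ku\to\con\KH$ along the Brauer lift $\KSp(\F_3)\to\con\KH$, and the projection to $ku$ is $\Hdg$. The Brauer lift identifies $\KSp(\F_3)$ with the connective cover of the fiber of $\psi^3-1$ on $\KH$ \cite{FP78}.
\end{proof}

\begin{prop}\label{prop:s}
For every prime $p$ there is a map $s\colon\con G\to\KSp(\Z)$ with $s\circ\con\gamma\simeq\per$. If $p$ is regular, then $s$ is an equivalence.
\end{prop}
\begin{proof}
We first show that $\Hdg\circ\per=-\ind$ in $KU^0(\con M)=P$. For a family of Riemann surfaces, the Grothendieck--Riemann--Roch theorem says that the Chern character of $1-H^1(\cO)$ is the fiber integral of the Todd class \cite{Mum83}. So the two classes agree on $\pi_{2n}M$ for $n>0$. On $\pi_0M$ both send the surface of genus $g$ to $g-1$. They are therefore equal by lemma \ref{lem:P}(iii).

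For $p=2$ it now follows from lemma \ref{lem:MG} that $\per$ corresponds to $-\gamma$ under the equivalence of fact \ref{fact:KSp}(ii). This proves the proposition in that case.

Let $p$ be odd, and let $\nu\colon\Sph\to K(\Z)$ be the unit. The smooth Riemann--Roch theorem of Dwyer, Weiss, and Williams \cite[\S8]{DWW03} applies to a surface bundle over a finite complex. It says that the alternating sum of the fiberwise homology groups, as a map to $\Omega^\infty K(\Z)$, is $\nu$ composed with the Becker--Gottlieb transfer. The local systems $H_0$ and $H_2$ are trivial. Hence the maps $\Omega^\infty(F\circ\per)$ and $\Omega^\infty(-\nu t)$ agree on all finite subcomplexes of $B\Gamma_\infty$. The $p$-completed target has compact homotopy groups, so there are no phantom maps, and the two maps are homotopic on $B\Gamma_\infty^+$.

The Bousfield--Kuhn functor \cite{Kuh08} recovers $L$ of a map of spectra from the underlying map of base-point components. So $F\circ\per$ and $-\nu t$ agree after applying $L$. By fact \ref{fact:KSp}(i) they then agree as maps $\con M\to K(\Z)^+$. The unit extends to $\nu\colon j\to K(\Z)^+$, and we define
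\[
s:=(-2\nu)\vee(-\mathrm{id})\colon\ \con G=j\vee\con KU^-\longrightarrow K(\Z)^+\vee\con KU^-\simeq\KSp(\Z).
\]
By lemma \ref{lem:Godd} we have $s\circ\con\gamma=(-\nu t,-\ind^-)\simeq\per$. For regular $p$ the map $s$ is an equivalence by fact \ref{fact:KSp}(i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

By theorem \ref{thm:rho} and proposition \ref{prop:s} the period map factors as
\[
\con M\xrightarrow{\ \partial\ }\con\Phi\xrightarrow{\ \rho\ }\con G\xrightarrow{\ s\ }\KSp(\Z).
\]
The trace is the fiber of $\partial$ by fact \ref{fact:trace}(i), so $\per\circ\trc$ is null. If $p$ is regular, then $\rho$ and $s$ are equivalences, and $\Sigma^{-1}\Wh\to\con M\to\KSp(\Z)$ is a cofiber sequence.

Now let $p$ be irregular, and suppose that the sequence of spaces is a fiber sequence for some choice of null-homotopy. By fact \ref{fact:KSp}(i) we have $\pi_{4k}\KSp(\Z)=\pi_{4k+1}\KSp(\Z)=0$ for $k\ge1$. So $\trc\colon\pi_n\Sigma^{-1}\Wh\to\pi_nM$ is surjective for $n=4k,4k+1$ and injective for $n=4k-1,4k$. By fact \ref{fact:trace}(i) this implies
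\begin{equation}\label{eq:vanish}
\pi_{4k}\Phi=\pi_{4k+1}\Phi=0\qquad\text{for all }k\ge1 .
\end{equation}

On the other hand $\cA^-\ne0$. By Nakayama's lemma there is a $k\ge1$ such that $\psi^a-1$ is not surjective on $\cA(-2k-1)$. By \eqref{eq:KPhi} this module is $KU^{4k+1}(\Phi)$. Its Pontryagin dual $KU_{4k+1}(\Phi;\Q_p/\Z_p)$ therefore contains a non-zero element fixed by $\psi^a$. Since $J$ is the fiber of $\psi^a-1$ on $KU$ and $\Phi$ is $K(1)$-local, this element lifts to $\pi_{4k+1}(\Phi;\Q_p/\Z_p)$. That group vanishes by \eqref{eq:vanish}, a contradiction. \qed

\subsection{Simply connected spaces}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Write $\mathcal LX$ for the free loop space. Let $T(X)$ be the fiber of
\[
\TC(\Sph[\Omega X])\longrightarrow\Sigma^\infty_+\mathcal LX\xrightarrow{\ \mathrm{ev}\ }\Sigma^\infty_+X ,
\]
so that $T(*)=\Sigma M$. The corresponding fiber for $K(\Sph[\Omega X])$ is $\Wh(X)$, and $\Omega^{\infty+1}\Wh(X)\simeq\cH(X)$ by \cite{WJR13}. For simply connected $X$, the spectrum $T(X)$ is the fiber of the circle transfer followed by $\mathrm{ev}$ \cite[Proposition 3.9]{BCC96}. Hence $\Omega^\infty T(X)\simeq\Omega B\Cobred(X)$ after $p$-completion, by \cite{Ste20}.

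The map $\Sph[\Omega X]\to\Sph$ is an isomorphism on $\pi_0$, so by \cite{DGM13} we have $\Wh(X)\simeq T(X)\times_{\Sigma M}\Wh$. After looping, this exhibits $\cH(X)$ as the pullback of $\trc\colon\cH(*)\to\Omega^\infty M$ along $\Omega^2B\Cobred(X)\to\Omega^\infty M$. By Theorem \ref{thm:A} it is therefore the fiber of the composite
\[
\Omega^2B\Cobred(X)\longrightarrow\Omega^\infty M\xrightarrow{\ \per\ }\Z\times BSp_\infty(\Z)^+ .\qedhere
\]
\end{proof}

\end{document}
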